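\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\def\T{\mathbb T}\def\R{\mathbb R}\def\E{\mathbb E}\def\Prob{\mathbb P}
\def\cN{\mathcal N}\def\cQ{\mathcal Q}\def\cB{\mathcal B}
\def\eps{\varepsilon}\def\a{\alpha}\def\one{\mathbf 1}
\def\Var{\operatorname{Var}}
\def\sump{\sideset{}{^*}\sum_p}

\title[Cauchy law for general observables]{The Cauchy law for general observables over a random rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem of Kesten says that the number of visits of a random circle rotation to an interval has Cauchy fluctuations. We extend it to observables with irregular Fourier coefficients. For every $f\in L^2$, we bound the distance between the normalized ergodic sums and the Cauchy law by a power of an explicit ratio. It follows that a function whose $L^2$ modulus of continuity is $O(s^{1/2})$, for instance any $\frac12$-H\"older function, either is a coboundary for almost every angle or obeys the Cauchy law. This regularity threshold is sharp. We also prove a Poisson law for the number of solutions in the Duffin--Schaeffer problem.
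\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a hyperbolic system, the Central Limit Theorem is a statement about a whole class of observables: a H\"older function of zero mean is either a coboundary or has Gaussian ergodic sums. For rotations, the role of the Gaussian is played by the Cauchy distribution
$$\mathfrak C(z)=\frac12+\frac1\pi\arctan z .$$
Let $(\a,x)$ be uniformly distributed on $\T^2$, where $\T=\R/\mathbb Z$, and let
$$S_N=S_N(\a,x)=\sum_{n=0}^{N-1}f(x+n\a).$$
Kesten \cite{K60,K62} proved that $S_N/(\sigma\ln N)$ converges in law to $\mathfrak C$, for a suitable $\sigma>0$, when $f$ is the centered indicator of an interval or $f(x)=\{x\}-\frac12$.

Later Cauchy laws for translations \cite{DF20,DS,LL} also concern particular observables, whose Fourier coefficients $c_k$ are known explicitly. There is a reason for this. The sum $S_N$ is dominated by the frequencies $k$ for which the distance from $k\a$ to the integers is very small compared with $|c_k|$. If the $c_k$ are regular, these resonances can be studied by continued fractions or homogeneous dynamics. For a general $f$ the $c_k$ are erratic, and even the existence of resonances is a problem of Duffin--Schaeffer type. In this paper we prove the Cauchy law for general observables.

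\medskip
\noindent{\sc A uniform Cauchy law.}
Let $f=\sum_{k\ne0}c_ke(kx)$ be a real function in $L^2(\T)$, where $e(x)=e^{2\pi ix}$. Let $F$ be its primitive of zero mean, and consider the Riemann sums
\begin{equation}\label{Fq}
F_q(x)=\frac1q\sum_{a=1}^qF\Big(x+\frac aq\Big)=\sum_{n\neq0}\frac{c_{nq}}{2\pi inq}\,e(nqx).
\end{equation}
With $\varphi$ denoting Euler's function, put
\begin{equation}\label{AB}
A_N=\pi\sum_{q\le N}\varphi(q)\iint_{\T^2}|F_q(y)-F_q(x)|\,dx\,dy,\qquad
B_N=\max_{1\le Q\le N}\Big(Q\sum_{|k|\ge Q}|c_k|^2\Big)^{1/2}.
\end{equation}
One may think of $A_N$ as the total weight of the resonances and of $B_N$ as a bound for the weight of one dyadic scale. We show that there are absolute constants $C,\kappa>0$ such that, for all $f$ and $N$ with $A_N>0$,
$$\sup_z\big|\Prob(S_N\le zA_N)-\mathfrak C(z)\big|\le C\,(B_N/A_N)^\kappa .$$
No monotonicity or arithmetic condition is imposed on the $c_k$, and $A_N$ may grow arbitrarily slowly.

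\medskip
\noindent{\sc Coboundary or Cauchy.}
The sequence $B_N$ is bounded exactly when $\|f(\cdot+s)-f\|_2=O(|s|^{1/2})$. This class contains the $\frac12$-H\"older functions, the Sobolev space $H^{1/2}$ and the functions of bounded variation. In it we obtain a complete answer. If $A_N$ is bounded, then $f$ is a coboundary for almost every $\a$. Otherwise $S_N/A_N$ converges to $\mathfrak C$. This alternative fails as soon as $B_N$ is allowed to grow, however slowly.

\medskip
\noindent{\sc Poisson law without monotonicity.}
The mechanism behind these results is simplest for the number of coprime solutions of $|q\a-p|<\psi(q)$. We show that this number is approximately Poisson whenever $\psi$ is small, the expected number of solutions is bounded, and no dyadic range of values of $\psi(q)/q$ carries much of it. The only arithmetic input is the variance bound of Koukoulopoulos, Maynard and Yang \cite{KMY}. It rules out two resonances on nearby scales, and it also makes distant scales independent.

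\medskip
Section \ref{ScP} treats the Poisson law and contains the arithmetic estimates used later. The results on ergodic sums are stated in Section \ref{ScC}. The uniform Cauchy law is proved in Sections \ref{ScR} and \ref{ScI}, and the alternative and its sharpness in Section \ref{ScD}. Earlier work is discussed in the notes that close the sections.

We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$. The constant is absolute, except in statements about a particular function. Lebesgue measure is denoted by $|\cdot|$, and $\sum^*_p$ is the sum over all integers $p$ coprime to $q$.

\section{Poisson Law for Duffin--Schaeffer sets.}\label{ScP}

\subsection{The result.}
For $0\le r\le\frac1{2q}$ let
$$E_q(r)=\{\a\in\T:\ |\a-p/q|<r\text{ for some $p$ coprime to }q\},\qquad |E_q(r)|=2\varphi(q)r.$$

\begin{Def}
A finitely supported sequence $(r_q)$ is \emph{admissible} if $0\le r_q\le\frac1{2q}$ for all $q$. Its \emph{mass} is $m=\sum_q\varphi(q)r_q$, and its \emph{counting function} is $\cN=\sum_q\one_{E_q(r_q)}$.
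\end{Def}

We regard $\cN$ as a random variable on $\T$. Its mean is $2m$.

\begin{Thm}\label{ThP}
Let $0<\eps\le\frac14$ and let $(r_q)$ be admissible. Suppose that $qr_q\le\eps$ for all $q$, and that
\begin{equation}\label{spread}
\sum_{q:\ \rho<r_q\le2\rho}\varphi(q)r_q\le\eps\qquad\text{for all }\rho>0 .
\end{equation}
Then for every integer $l\ge0$,
$$\Prob(\cN=l)=e^{-2m}\frac{(2m)^l}{l!}+O\big((1+m)\eps^{1/24}\big).$$
\end{Thm}

Write $\|q\a\|'$ for the minimum of $|q\a-p|$ over $p$ coprime to $q$.

\begin{Cor}\label{CrP}
Let $a_1<a_2<\cdots$ be positive integers such that $L_N=\sum_{n\le N}\frac{\varphi(a_n)}{na_n}\to\infty$. Then for every $s>0$,
$$\lim_{N\to\infty}\Prob\Big(L_N\min_{n\le N}n\|a_n\a\|'\ge s\Big)=e^{-2s}.$$
\end{Cor}

\begin{proof}
Take $r_{a_n}=s/(na_nL_N)$ for $n\le N$, so that $m=s$. When $na_n$ varies by a factor less than $2$, so does $n$. Hence Theorem \ref{ThP} applies with $\eps=2s/L_N$.
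\end{proof}

\subsection{Consequences of the variance bound.}
The following is \cite[Theorem 2]{KMY}, with $\psi(q)=qr_q$ and with the free exponent taken to be $\frac12$. As stated in the remark following that theorem, it is valid for small masses as well as large ones.

\begin{Thm}[\cite{KMY}]
Every admissible sequence satisfies $\Var(\cN)\le2m+O(m^{3/2})$.
\end{Thm}

We shall use it in two forms:
\begin{equation}\label{pairs}
\sum_{q\ne q'}|E_q(r_q)\cap E_{q'}(r_{q'})|=\E\,\cN(\cN-1)\ll m^{3/2}+m^2,
\end{equation}
\begin{equation}\label{var}
\|\cN-\E\cN\|_2\ll(1+m)^{3/4}.
\end{equation}
The first says that double events are rare when the mass is small. It will be combined with the following remark. Suppose that $|Z_q|=1$ and that $Z_q=1$ outside an event $\Omega_q$. If $n$ is the number of the $\Omega_q$ that occur, then
\begin{equation}\label{lin}
\Big|\prod_qZ_q-1-\sum_q(Z_q-1)\Big|\le3n(n-1).
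\end{equation}
Indeed, the left side vanishes for $n\le1$ and never exceeds $2+2n$.

The second form, applied to enlarged radii, gives equidistribution on coarser scales.

\begin{Lem}\label{LmEq}
Let $(r_q)$ have mass $m$, and let $\Lambda\ge1$ be such that $(\Lambda r_q)$ is admissible. Let $V_q:\R\to\mathbb C$ be measurable functions with $|V_q|\le2\cdot\one_{(-r_q,r_q)}$, and put
$$Y(\a)=\sum_q\sump V_q(\a-p/q).$$
If $G:\T\to\mathbb C$ is $\ell$-Lipschitz and $|G|\le1$, then
$$\Big|\int YG-\int Y\int G\Big|\ll\Lambda\ell\sum_q\varphi(q)r_q^2+\Lambda^{-1/4}(1+m).$$
\end{Lem}

\begin{proof}
For $r_q>0$ let $\beta_q=(2\Lambda r_q)^{-1}\int V_q$, so that $|\beta_q|\le2/\Lambda$. Put $\bar Y=\sum_q\beta_q\one_{E_q(\Lambda r_q)}$. The function $V_q-\beta_q\one_{(-\Lambda r_q,\Lambda r_q)}$ has zero integral, has $L^1$ norm at most $8r_q$, and vanishes outside $(-\Lambda r_q,\Lambda r_q)$. Therefore $\int Y=\int\bar Y$ and
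$$\Big|\int(Y-\bar Y)G\Big|\le8\Lambda\ell\sum_q\varphi(q)r_q^2 .$$
It remains to bound $\|\bar Y-\int\bar Y\|_2$. Splitting into four parts, we may assume that $\beta_q\ge0$. Then
$$\bar Y=\int_0^{2/\Lambda}\sum_{q:\,\beta_q>v}\one_{E_q(\Lambda r_q)}\,dv,$$
and \eqref{var} gives $\|\bar Y-\int\bar Y\|_2\ll\Lambda^{-1}(1+\Lambda m)^{3/4}\le\Lambda^{-1/4}(1+m)$.
\end{proof}

\subsection{Proof of Theorem \ref{ThP}.}
Let $\eta=\eps^{1/12}$. By \eqref{spread}, we can merge consecutive layers $\{q:2^{-i-1}<r_q\le2^{-i}\}$ into $O((1+m)/\eta)$ groups of masses $m_j\le2\eta$. Order the groups by decreasing radii, and let $\cN_j$ be their counting functions.

Fix $j$ and $t\in\R$, and put
$$\Pi=e^{it(\cN_1+\dots+\cN_{j-1})},\qquad Y=(e^{it}-1)\cN_j.$$
By \eqref{pairs} and \eqref{lin}, we have $\|Y\|_2\ll1$ and $\E(\Pi e^{it\cN_j})=\E\Pi+\E(Y\Pi)+O(\eta^{3/2})$.

Choose $\rho$ such that $r_q\le\rho$ in the $j$-th group and $r_q>\rho$ in the earlier ones. By \eqref{spread},
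$$\sum_{r_q>\rho}\varphi(q)\le2\eps/\rho,\qquad\sum_{r_q\le\rho}\varphi(q)r_q^2\le2\eps\rho .$$
Thus $\Pi$ is a step function with at most $4\eps/\rho$ jumps. Its average $G(\a)$ over $[\a,\a+\rho]$ is $(2/\rho)$-Lipschitz, and $\|\Pi-G\|_2\ll\eps^{1/2}$. Lemma \ref{LmEq} with $\Lambda=\eps^{-1/2}$ now gives $\E(Y\Pi)=\E Y\,\E\Pi+O(\eps^{1/8})$. Since $\eta^{3/2}=\eps^{1/8}$, we get
$$\E(\Pi e^{it\cN_j})=\exp\big(2m_j(e^{it}-1)\big)\,\E\Pi+O(\eps^{1/8}).$$
The exponential has modulus at most $1$, so by induction
$$\E e^{it\cN}=\exp\big(2m(e^{it}-1)\big)+O\big((1+m)\eps^{1/24}\big).$$
Taking Fourier coefficients in $t$ completes the proof. \hfill$\square$

\subsection{Notes.}
The Poisson law for large partial quotients is due to Doeblin \cite{Doe} and Iosifescu \cite{Io}, and the law of the largest one to Galambos \cite{Ga}. Theorem \ref{ThP} and Corollary \ref{CrP} are their counterparts for arbitrary denominators. The Duffin--Schaeffer conjecture was proved in \cite{KM}, and the asymptotic number of solutions was found in \cite{ABH,KMY}. Condition \eqref{spread} cannot be omitted: for $r_q=q^{-2}$, $Q\le q\le2Q$, the function $\cN$ is bounded uniformly in $Q$.

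Treating close and well separated rare events by different estimates is a standard device, see \cite{Se}. We follow the pattern of \cite[Section 2]{DFL}, where close events must rarely occur together and separated ones must be almost independent. There both properties are verified by means of exponential mixing.

\section{Cauchy Law for ergodic sums.}\label{ScC}

\subsection{Results.}
From now on $f\in L^2(\T)$ is real and has zero mean, and $A_N$, $B_N$ are given by \eqref{AB}. Both are seminorms in $f$.

\begin{Thm}\label{ThC}
Let $\kappa=1/2000$. For every $f$ and $N$ with $A_N>0$,
$$\sup_{z\in\R}\big|\Prob(S_N\le zA_N)-\mathfrak C(z)\big|\ll(B_N/A_N)^\kappa .$$
\end{Thm}

We have not tried to optimize $\kappa$. Let $\cB$ be the class of $f$ for which $B_N$ is bounded. By Parseval's identity, this is the Besov class defined by $\|f(\cdot+s)-f\|_2=O(|s|^{1/2})$. We call $f$ a \emph{coboundary for $\a$} if $f(x)=u(x+\a)-u(x)$ almost everywhere for some measurable $u$.

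\begin{Thm}\label{ThD}
Let $f\in\cB$.

(a) If $A_N$ is bounded, then $f$ is a coboundary for almost every $\a$, and $S_N$ converges in law without normalization.

(b) If $A_N\to\infty$, then $S_N/A_N$ converges in law to $\mathfrak C$, and the set of $\a$ for which $f$ is a coboundary has measure zero.
\end{Thm}

By convergence of types, no $f\in\cB$ has a nondegenerate limit law other than a Cauchy law, along any subsequence and with any normalization tending to infinity. The next result shows that the growth condition defining $\cB$ cannot be relaxed.

\begin{Thm}\label{ThS}
Let $b_n>0$ and $b_n\to\infty$. There exist $f$ with $B_n=O(b_n)$ and sequences $N_j,\lambda_j\to\infty$ such that $S_{N_j}/\lambda_j$ converges in law to a nondegenerate integer valued random variable.
\end{Thm}

\subsection{The size of the normalization. Examples.}
Since $F_q$ has zero mean,
\begin{equation}\label{L1}
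\|F_q\|_1\le\iint|F_q(y)-F_q(x)|\,dx\,dy\le2\|F_q\|_1 .
\end{equation}

\begin{Lem}\label{LmA}
(a) $\|S_N\|_{L^2(\T^2)}=\sqrt N\|f\|_2$ and $A_N\ll\sqrt N\|f\|_2$.

(b) $\displaystyle\frac12\sum_{k=1}^N\frac{\varphi(k)}k|c_k|\le A_N\le2\sum_{k=1}^N|c_k|+O(B_N)$.
\end{Lem}

\begin{proof}
The points $x+n\a$ are uniform and pairwise independent, which gives the first identity. By \eqref{Fq} and the Cauchy--Schwarz inequality,
$$A_N\le2\pi\sum_{q\le N}q\|F_q\|_2\le\sqrt N\Big(\sum_{n\ne0}n^{-2}\sum_q|c_{nq}|^2\Big)^{1/2}\ll\sqrt N\|f\|_2 .$$
The lower bound in (b) follows from $\|F_q\|_1\ge|c_q|/(2\pi q)$. For the upper bound, the frequencies $|k|>N$ contribute $O(B_N)$ by (a). For the others, bound \eqref{Fq} term by term and use $\sum_{q|k}\varphi(q)=|k|$.
\end{proof}

Theorem \ref{ThC} gives the Cauchy law in each of the following cases.

\smallskip
(i) If $|c_k|\asymp1/|k|$, with arbitrary phases, then $B_N\ll1$ and $A_N\asymp\ln N$. An example is the Hardy--Littlewood series $\sum_{k\ge1}k^{-1}\cos(k\ln k+2\pi kx)$, which is $\frac12$-H\"older \cite[Chapter V]{Zy}. For any larger H\"older exponent $\sum|c_k|$ converges, and Theorem \ref{ThD}(a) applies.

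(ii) For the series $\sum p^{-1}\sin2\pi px$ over the primes, and for the absolutely continuous function $\sum_{k\ge2}(k\ln k)^{-1}\sin2\pi kx$, we have $B_N\ll1$ and $A_N\asymp\ln\ln N$.

(iii) For $\sum_{k\ge1}d(k)k^{-1}\sin2\pi kx$, where $d$ is the divisor function, we have $B_N\asymp\ln^{3/2}N$ and $A_N\asymp\ln^2N$. This function is not in $\cB$.

(iv) Let $a\ge0$. Suppose that $k|c_k|\ll\ln^a(2k)$ for all $k\ge1$, and that the reverse inequality holds on a set of positive lower density. Since $\sum_{k\le X}k/\varphi(k)\ll X$, we may assume that $\varphi(k)\gg k$ on this set. Hence $B_N\ll\ln^aN$ and $A_N\asymp\ln^{a+1}N$.

\subsection{Notes.}
For $f(x)=\{x\}-\frac12$ we have $F_q(x)=q^{-2}F(qx)$ and $\iint|F(y)-F(x)|=\frac1{24}$, so $A_N\sim\frac1{4\pi}\ln N$. This agrees with the value of Kesten's constant computed by Borda \cite{Bo}, and Theorem \ref{ThC} adds a rate of convergence. Cauchy laws for random boxes in higher dimension are proved in \cite{DF20}, for a random time in \cite{DS}, and for a class of flows on $\T^2$ in \cite{LL}. Observables with a pole are in a different regime, see \cite{SU}.

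Question 1 of \cite{DF15} asks for the law of $S_N/\ln N$ when $f$ is smooth apart from finitely many singularities $a_j^\pm\ln|x-x_j|$. For such $f$ one has $kc_k=P_1(k)\ln k+P_0(k)+o(1)$, where $P_0,P_1$ are linear combinations of the $e(-kx_j)$, and $P_1\equiv0$ exactly when $a_j^+=a_j^-$ for all $j$. So example (iv) applies. The law is Cauchy, with normalization of order $\ln N$ if all the singularities are symmetric and of order $\ln^2N$ otherwise.

\section{Reduction to resonances.}\label{ScR}

\subsection{Truncation. Proof of Theorem \ref{ThC}.}
In Sections \ref{ScR} and \ref{ScI}, $\eps$ is smaller than a suitable absolute constant, and
$$K=\eps^{-1/200},\qquad|t|\le K^{1/8}.$$

\begin{Prop}\label{PrMain}
Let $f$ be a trigonometric polynomial of degree at most $\eps N$ such that
\begin{equation}\label{H}
A_N=1+O(\eps^{1/2}),\qquad\sum_{|k|\ge Q}|c_k|^2\le\frac{\eps^2}Q\quad\text{for all }Q>0 .
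\end{equation}
Then $\E e^{itS_N}-e^{-|t|}\ll\min(K^{-1/8},|t|^{1/2})$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{ThC}]
Scale $f$ so that $A_N=1$ and put $\eps=B_N$. We may assume that $\eps$ is small. Let $\bar f$ be the part of $f$ with frequencies $|k|\le\eps N$. Then $\sqrt N\|f-\bar f\|_2\le\eps^{1/2}$. By Lemma \ref{LmA}(a), $\bar f$ satisfies \eqref{H}, and replacing $f$ by $\bar f$ changes $\E e^{itS_N}$ by at most $|t|\eps^{1/2}$. So the conclusion of Proposition \ref{PrMain} holds for $f$ too. Esseen's smoothing inequality \cite[Chapter V]{Pe} gives
$$\sup_z|\Prob(S_N\le z)-\mathfrak C(z)|\ll\int_{|t|\le K^{1/8}}\frac{|\E e^{itS_N}-e^{-|t|}|}{|t|}\,dt+K^{-1/8}\ll K^{-1/8}\ln K\ll\eps^\kappa.\qedhere$$
\end{proof}

\subsection{The transfer function as a Hilbert transform.}
For a real measure $\nu$ on $\T$ that is finitely supported or has a smooth density, let
$$H\nu(\a)=\mathrm{p.v.}\int\pi\cot\pi(\a-\beta)\,d\nu(\beta).$$
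We use Kolmogorov's weak type inequality and the $L^2$ identity (see \cite{Lo,Zy}):
\begin{equation}\label{Hilb}
|\{|H\nu|>s\}|\ll\|\nu\|/s,\qquad\|H\varrho\|_2=\pi\Big\|\varrho-\int\varrho\Big\|_2 .
\end{equation}

\begin{Lem}\label{LmH}
Let $f$ be a trigonometric polynomial of zero mean, and put
$$\nu_x=\sum_qF_q(x)\sum_{\substack{1\le p\le q\\(p,q)=1}}\delta_{p/q},\qquad h(\a,x)=H\nu_x(\a),\qquad u(\a,x)=h(\a,x)-\tfrac12f(x).$$
Then $f(x)=u(\a,x+\a)-u(\a,x)$ for irrational $\a$, and
\begin{equation}\label{weak}
\Prob(|h|>s)\ll\frac1s\sum_q\varphi(q)\|F_q\|_1 .
\end{equation}
\end{Lem}

\begin{proof}
The equation is solved by $\sum_kc_ke(kx)/(e(k\a)-1)$, and
$$\frac1{e(k\a)-1}=-\frac12+\frac{\cot\pi k\a}{2i}=-\frac12+\frac1{2\pi ik}\sum_{a=1}^{|k|}\pi\cot\pi\Big(\a-\frac a{|k|}\Big).$$
A reduced fraction $p/q$ appears on the right exactly when $q$ divides $k$. Summing over $k$ and using \eqref{Fq}, we obtain $u$. The bound \eqref{weak} follows from \eqref{Hilb} by integration in $x$.
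\end{proof}

\subsection{Estimates on a fixed scale.}
Until the end of Section \ref{ScI}, $f$ is as in Proposition \ref{PrMain}. Since $F_q=0$ for $q>\eps N$, we only consider denominators $q\le\eps N$. For a set $\cQ$ of denominators let
$$\mu_q=\varphi(q)\|F_q\|_1,\qquad\mu(\cQ)=\sum_{q\in\cQ}\mu_q,\qquad m_\cQ(x)=\sum_{q\in\cQ}\varphi(q)|F_q(x)| .$$
By \eqref{L1} and \eqref{H}, $\sum_q\mu_q\le1$. Define the majorants
$$w_q=\frac1q\sum_{n\ne0}|n|^{-3/4}|c_{nq}| .$$
From \eqref{Fq} and the inequality $|e(v)-1|\le2\pi|v|^{1/4}$ we get
\begin{equation}\label{Hold}
|F_q|\le w_q,\qquad|F_q(x+s)-F_q(x)|\le w_q(q|s|)^{1/4}.
\end{equation}

\begin{Lem}\label{LmW}
For all $Q>0$ and $\theta\in\{\frac1{12},\frac14\}$,
$$\sum_{q\ge Q}q^2w_q^2\ll\frac{\eps^2}Q,\qquad\sum_{q\le Q}qw_q\Big(\frac qQ\Big)^\theta\ll\eps,\qquad\sum_{q\ge Q}w_q\ll\frac\eps Q .$$
In particular, $\mu_q\le qw_q\ll\eps$.
\end{Lem}

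\begin{proof}
By Minkowski's inequality and \eqref{H}, the square root of the first sum is at most $\sum_{n\neq0}|n|^{-3/4}\eps(|n|Q)^{-1/2}$. The Cauchy--Schwarz inequality then gives $\sum_{Q\le q\le2Q}qw_q\ll\eps$ for all $Q$. The other two bounds follow by dyadic summation.
\end{proof}

\begin{Lem}\label{LmV}
Let $\Gamma_q=\gamma_q\circ F_q$, where each $\gamma_q:\R\to[0,\infty)$ is $1$-Lipschitz. Then
$$\Var\Big(\sum_q\varphi(q)\Gamma_q\Big)\ll\eps\sum_q\varphi(q)\int\Gamma_q .$$
In particular, $\|m_\cQ\|_2\ll\mu(\cQ)+\eps$.
\end{Lem}

\begin{proof}
Let $q\le q'$. As $\Gamma_{q'}$ has period $1/q'$, the covariance of $\Gamma_q$ and $\Gamma_{q'}$ equals
$$\int_\T\int_0^1\big(\Gamma_q(x)-\Gamma_q(x+\tau/q')\big)\Gamma_{q'}(x)\,d\tau\,dx .$$
By \eqref{Hold}, this is at most $w_q(q/q')^{1/4}\int\Gamma_{q'}$ in absolute value. Multiply by $\varphi(q)\varphi(q')$ and sum, first over $q\le q'$, using Lemma \ref{LmW}.
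\end{proof}

\subsection{Localization near the poles.}
The function $h(\cdot,x)$ has a pole with residue $F_q(x)$ at $p/q$. We show that the pole only matters at distances comparable with this residue.

Fix a smooth even probability density $\omega$ that is supported in $[-1,1]$ and is nonincreasing on $[0,1]$. The function $g(v)=\mathrm{p.v.}\int\frac{\omega(s)}{v-s}\,ds$ is odd and smooth. Both $g$ and $g'$ are bounded, and $g(v)=1/v+O(|v|^{-3})$ for $|v|\ge2$. Let $\chi$ be the even continuous function that equals $1$ for $2/K\le|v|\le K^2/2$, vanishes for $|v|\le1/K$ and for $|v|\ge K^2$, and is linear on the remaining intervals. Put
$$\Theta_0(v)=\frac1v-\frac1Kg\Big(\frac vK\Big),\qquad\Theta=\chi\Theta_0 .$$
Then $\Theta$ is odd, vanishes for $|v|\ge K^2$, has Lipschitz constant $O(K^2)$, and
\begin{equation}\label{Theta}
\Theta(v)-1/v\ll\min(1/K,1/|v|)\qquad\text{for }|v|\ge2/K .
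\end{equation}
With the convention that $\Theta(v/a)=0$ when $a=0$, define
$$\xi_q(\a,x)=\sump\Theta\Big(\frac{\a-p/q}{F_q(x)}\Big),\qquad Z_q(\a,x,y)=\exp\big(it[\xi_q(\a,y)-\xi_q(\a,x)]\big).$$
The radii $K^2|F_q(x)|$ are admissible by Lemma \ref{LmW}, and $\xi_q(\a,x)=0$ unless $\a\in E_q(K^2|F_q(x)|)$.

\begin{Lem}\label{LmLoc}
$\displaystyle\E e^{itS_N}=\E\prod_qZ_q(\a,x,x+N\a)+O(K^{-1/8})$.
\end{Lem}

\begin{proof}
By Lemma \ref{LmH}, $S_N=u(\a,x+N\a)-u(\a,x)$. Both $(\a,x)$ and $(\a,x+N\a)$ are uniform on $\T^2$, and $\|f\|_2\le\eps$. So it is enough to prove that
\begin{equation}\label{loc}
\E\min\Big(1,\Big|h-\sum_q\xi_q\Big|\Big)\ll K^{-1/4}.
\end{equation}
Fix $x$, write $a_q=F_q(x)$ and $m=\sum\varphi(q)|a_q|$, and omit the $q$ with $a_q=0$. Spreading out the atoms of $\nu_x$, we form the density
$$\varrho(\a)=\frac1K\sum_q\operatorname{sgn}(a_q)\sump\omega\Big(\frac{\a-p/q}{K|a_q|}\Big)=\frac1K\int_0^1|\omega'(s)|\,\big(\cN_s^+(\a)-\cN_s^-(\a)\big)\,ds .$$
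Here $\cN_s^\pm$ is the counting function of the radii $sK|a_q|$, restricted to $\pm a_q>0$. By \eqref{var} and \eqref{Hilb},
$$\|H\varrho\|_2\ll K^{-1}(1+Km)^{3/4}\le K^{-1/4}(1+m).$$
The partial fraction expansion of the cotangent gives
$$h(\a,x)-H\varrho(\a)=\sum_q\sump\Theta_0\Big(\frac{\a-p/q}{a_q}\Big).$$
Now replace $\Theta_0$ by $\Theta$. The cutoff near $0$ only matters on a set of $\a$ of measure at most $4m/K$. Since $\Theta_0(v)\ll K^2|v|^{-3}$ for $|v|\ge K^2/2$, the cutoff at infinity changes the sum by $O(m/K^2)$ in $L^1$. Integrating in $x$ and using $\E m\le1$, we obtain \eqref{loc}.
\end{proof}

\begin{Lem}\label{LmReg}
Let $(\a,x,y)$ be a random point such that $(\a,x)$ and $(\a,y)$ are uniform on $\T^2$. Then for all real $s,s'$,
$$\E|Z_q(\a+s,x,y+s')-Z_q(\a,x,y)|\ll K^7q\big(|s|+w_q(q|s'|)^{1/4}\big).$$
\end{Lem}

\begin{proof}
For real $a,b$ we have
$$\int_\R\Big|\Theta\Big(\frac{v+s}a\Big)-\Theta\Big(\frac va\Big)\Big|dv\le|s|\int|\Theta'|\ll K^4|s|,$$
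$$\int_\R\Big|\Theta\Big(\frac va\Big)-\Theta\Big(\frac vb\Big)\Big|dv\le|a-b|\int|v\Theta'(v)|\,dv\ll K^6|a-b| .$$
For the second bound, differentiate in $a$. If $ab\le0$, pass through $0$, using that $\Theta(\cdot/a)\to0$ in $L^1$ as $a\to0$. It remains to sum over $p$ modulo $q$ and to use \eqref{Hold} and $|t|\le K$.
\end{proof}

\subsection{Notes.}
The separation of resonant and nonresonant terms is the starting point of \cite{K60} and \cite{DF20}. In \cite{DF20} the nonresonant terms are removed by orthogonality in $x$. That argument measures $F_q$ in $L^2$, whereas $A_N$ is built from $L^1$ norms. For this reason we freeze $x$ and use a decomposition of Calder\'on--Zygmund type in $\a$. The link between Hilbert transforms of positive atomic measures and the Cauchy law goes back to Boole; see \cite{Lo,AW}.

\section{Independence of the resonances.}\label{ScI}

\subsection{Intermediate models. Proof of Proposition \ref{PrMain}.}
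The factor $Z_q(\a,x,x+N\a)$ depends on $\a$ on two scales. Its first argument is tested on a scale of roughly $q^{-2}$, and its last argument produces oscillations of period $(Nq)^{-1}$. These scales interlace as $q$ varies. We replace the arguments by independent variables, starting from the finest scale.

Let $\a,x,\a_q,y_q$ ($q\le\eps N$) be independent and uniform on $\T$. For $T>0$ put
$$\a_q^T=\begin{cases}\a&\text{if }q^2\le T,\\\a_q&\text{if }q^2>T,\end{cases}\qquad y_q^T=\begin{cases}x+N\a&\text{if }Nq\le T,\\y_q&\text{if }Nq>T,\end{cases}$$
$$Z_q^T=Z_q(\a_q^T,x,y_q^T),\qquad\Phi(T)=\E\prod_qZ_q^T .$$
Note that $q^2\le Nq$. The main term of Lemma \ref{LmLoc} is $\Phi(N^2)$, while the factors in $\Phi(\frac12)$ are independent given $x$.

\begin{Prop}\label{PrRep}
$\Phi(N^2)-\Phi(\frac12)\ll K^{-1}$.
\end{Prop}

\begin{Prop}\label{PrInd}
$\Phi(\frac12)-e^{-|t|}\ll K^{-1/4}$.
\end{Prop}

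\begin{proof}[Proof of Proposition \ref{PrMain}]
Lemma \ref{LmLoc} and the two propositions give the bound $K^{-1/8}$. By Lemma \ref{LmH}, $\Prob(|S_N|>s)\ll1/s$. Hence $\E|S_N|^{1/2}\ll1$ and $\E e^{itS_N}-1\ll|t|^{1/2}$, which gives the other bound.
\end{proof}

\subsection{Double resonances.}
Let $\eta=\eps^{1/12}$. We have $Z_q^T=1$ outside the event
$$\Omega_q^T=\big\{\a_q^T\in E_q(K^2|F_q(x)|)\big\}\cup\big\{\a_q^T\in E_q(K^2|F_q(y_q^T)|)\big\}.$$
Since $(\a_q^T,x)$ and $(\a_q^T,y_q^T)$ are uniform on $\T^2$,
\begin{equation}\label{single}
\Prob(\Omega_q^T)\le4K^2\mu_q .
\end{equation}

\begin{Lem}\label{LmCl}
If $\mu(\cQ)\le\eta$, then for every $T$,
$$\sum_{q,q'\in\cQ,\ q\ne q'}\Prob(\Omega_q^T\cap\Omega_{q'}^T)\ll K^4\eta^{3/2}.$$
\end{Lem}

\begin{proof}
For $q\in\cQ$ and $(x,y)\in\T^2$ define
$$r_q(x,y)=K^2\Big(|F_q(x)|+|F_q(y)|+w_q(q/N)^{1/12}\Big)+q^{-3/2}N^{-1/2}.$$
Since $q\le\eps N$, Lemma \ref{LmW} shows that these radii are admissible and that their mass is $O\big(K^2(m_\cQ(x)+m_\cQ(y)+\eps^{1/2})\big)$. By Lemma \ref{LmV}, the mass has norm $O(K^2\eta)$ in $L^2(\T^2)$. So if
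$$P_{q,q'}=\iint\big|E_q(r_q(x,y))\cap E_{q'}(r_{q'}(x,y))\big|\,dx\,dy,$$
then \eqref{pairs} gives $\sum_{q\ne q'}P_{q,q'}\ll K^4\eta^{3/2}$.

Let $\cQ_0=\{q\in\cQ:q^2\le T\}$ and $\cQ_1=\cQ\setminus\cQ_0$. For distinct $q,q'\in\cQ_0$, the event $\Omega_q^T\cap\Omega_{q'}^T$ is the union of the four events
$$\big\{\a\in E_q(K^2|F_q(v)|)\cap E_{q'}(K^2|F_{q'}(v')|)\big\},\qquad v\in\{x,y_q^T\},\quad v'\in\{x,y_{q'}^T\}.$$
We claim that each of them has probability at most $P_{q,q'}$. This is clear if $v=v'$, since then $(\a,v)$ is uniform on $\T^2$. It is also clear if $v=y_q$ or $v'=y_{q'}$, since then $(\a,v,v')$ is uniform on $\T^3$. Up to exchanging $q$ and $q'$, there remains the case $v=x$, $v'=x+N\a$. Let $\tau$ be uniform on $[0,1]$ and independent of everything else.

(I) Suppose that $Nq'^2\ge q^3$. Replace $\a$ by $\a+\tau/(Nq')$, which does not change the probability. The shift is at most $q^{-3/2}N^{-1/2}$ and at most $q'^{-3/2}N^{-1/2}$, so it is absorbed by the last terms of $r_q$ and $r_{q'}$. The point $v'$ becomes $x+N\a+\tau/q'$. Since $F_{q'}$ has period $1/q'$, its value at this point has, given $(\a,x)$, the law of $F_{q'}(y)$ with $y$ uniform. The claim follows.

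(II) Suppose that $Nq'^2<q^3$, that is, $(q'/q)^3<q'/N$. Replace $x$ by $x+\tau/q$. By \eqref{Hold}, the value $F_{q'}(x+N\a)$ changes by at most $w_{q'}(q'/N)^{1/12}$, which is absorbed in $r_{q'}$. Given $(\a,x)$, the value $F_q(x+\tau/q)$ has the law of $F_q(y)$ with $y$ uniform. As $(\a,x+N\a)$ is uniform, the claim follows again.

Thus the pairs in $\cQ_0$ contribute $O(K^4\eta^{3/2})$. Together with \eqref{single}, this shows that $n_0=\sum_{q\in\cQ_0}\one_{\Omega_q^T}$ satisfies $\|n_0\|_2\ll K^2\eta^{1/2}$.

If $q'\in\cQ_1$, then $\Omega_{q'}^T$ is determined by $(\a_{q'},x,y_{q'})$. Given $x$, it is therefore independent of all the other events. Moreover
$$D(x):=\sum_{q'\in\cQ_1}\Prob(\Omega_{q'}^T\mid x)\le2K^2(m_\cQ(x)+\eta),\qquad\text{so}\quad\|D\|_2\ll K^2\eta .$$
The remaining pairs contribute at most $\E(2n_0D+D^2)\ll K^4\eta^{3/2}$.
\end{proof}

\subsection{One band of scales. Proof of Proposition \ref{PrRep}.}

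\begin{Lem}\label{LmStep}
Let $\frac12\le T<T'$ and $\cQ=\{q:\ T<q^2\le T'\text{ or }T<Nq\le T'\}$. If $\mu(\cQ)\le\eta$, then $\Phi(T')-\Phi(T)\ll K^7\eps^{1/8}$.
\end{Lem}

\begin{proof}
For $q\notin\cQ$ we have $Z_q^T=Z_q^{T'}$. Put
$$\Pi=\prod_{q\notin\cQ}Z_q^T,\qquad Y=\sum_{q\in\cQ}(Z_q^T-1),\qquad Y'=\sum_{q\in\cQ}(Z_q^{T'}-1).$$
By \eqref{lin}, \eqref{single} and Lemma \ref{LmCl},
\begin{equation}\label{step0}
\Phi(T')-\Phi(T)=\E\big((Y'-Y)\Pi\big)+O(K^4\eps^{1/8}),\qquad\|Y\|_2+\|Y'\|_2\ll K^2 .
\end{equation}

{\it Step 1. Smoothing.} Regard $\Pi$ as a function of $\a$, the other variables being parameters. It does not involve $\a_q$ or $y_q$ for $q\in\cQ$. Let
$$\Delta=\frac{\eps^{1/2}}T,\qquad G(\a)=\frac1\Delta\int_0^\Delta\Pi(\a+s)\,ds .$$
Then $|G|\le1$ and $G$ is $(2/\Delta)$-Lipschitz. For $0\le s\le\Delta$, Lemmas \ref{LmReg} and \ref{LmW} give
$$\E|\Pi(\a+s)-\Pi(\a)|\ll K^7\Big(\sum_{q^2\le T}q\Delta+\sum_{Nq\le T}qw_q(qN\Delta)^{1/4}\Big)\ll K^7\eps^{1/2}.$$
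Hence $\|\Pi-G\|_2\ll K^4\eps^{1/4}$. We may replace $\Pi$ by $G$ in \eqref{step0} at a cost of $O(K^6\eps^{1/4})$.

{\it Step 2. The last argument.} Let $T<Nq\le T'$, so that $Z_q^{T'}=Z_q(\a,x,x+N\a)$. Let $\tau$ be uniform on $[0,1]$ and independent of everything else, and let $s=\tau/(Nq)$. The function $Z_q$ has period $1/q$ in its last argument, and $G$ does not involve $y_q$. Therefore
\begin{align*}
\E\big[(Z_q(\a,x,y_q)-1)G(\a)\big]&=\E\big[(Z_q(\a,x,x+N\a+\tau/q)-1)G(\a)\big]\\
&=\E\big[(Z_q(\a-s,x,x+N\a)-1)G(\a-s)\big].
\end{align*}
By Lemma \ref{LmReg}, \eqref{single} and the Lipschitz bound for $G$, this differs from $\E[(Z_q^{T'}-1)G]$ by
$$O\Big(\frac{K^7}N+\frac{K^2w_q}{N\Delta}\Big).$$
By Lemma \ref{LmW}, the sum of these errors over $T/N<q\le\eps N$ is $O(K^7\eps+K^2\eps^{1/2})$. For the other $q\in\cQ$ we already have $Z_q^{T'}=Z_q(\a,x,y_q)$. So we may replace $Y'$ by $\sum_{q\in\cQ}(Z_q(\a,x,y_q)-1)$.

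{\it Step 3. The first argument.} Every $q\in\cQ$ has $Nq>T$, so $y_q^T=y_q$. The terms with $q^2\le T$ now cancel with those of $Y$, and we are left with
$$\E\Big[G(\a)\sum_{T<q^2\le T'}\big(Z_q(\a,x,y_q)-Z_q(\a_q,x,y_q)\big)\Big].$$
Freeze all the variables except $\a$ and the $\a_q$ with $q\in\cQ$. The conditional expectation is then the difference estimated in Lemma \ref{LmEq}, for
$$V_q(v)=\exp\big(it[\Theta(v/F_q(y_q))-\Theta(v/F_q(x))]\big)-1,\qquad r_q=K^2(|F_q(x)|+|F_q(y_q)|).$$
Take $\Lambda=\eps^{-1/2}$ and $\ell=2/\Delta$. By Lemma \ref{LmW}, the sequence $(\Lambda r_q)$ is admissible and $\sum_{q^2>T}\varphi(q)r_q^2\ll K^4\eps^2/T$. The expected mass of $(r_q)$ is at most $2K^2$. So the expression above is $O(K^4\eps+K^2\eps^{1/8})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PrRep}]
The measure $\sum_q\mu_q(\delta_{q^2}+\delta_{Nq})$ on $(\frac12,N^2]$ has total mass at most $2$, and its atoms have size $O(\eps)$. So this interval can be cut into $O(1/\eta)$ intervals $(T,T']$ of measure at most $\eta$. Lemma \ref{LmStep} applies to each of them. The total error is $O(K^7\eps^{1/24})$, and $K^7\eps^{1/24}=\eps^{1/150}\le K^{-1}$.
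\end{proof}

\subsection{The independent model. Proof of Proposition \ref{PrInd}.}
For real $a,b$ put
$$J(a,b)=\int_\R\Big(1-\cos t\big[\Theta(v/b)-\Theta(v/a)\big]\Big)dv .$$
Conditioning on $x$ and using that $\Theta$ is odd, we find
$$\Phi(\tfrac12)=\E\prod_q(1-\zeta_q(x)),\qquad\zeta_q(x)=\varphi(q)\int_\T J(F_q(x),F_q(y))\,dy\ \ge0.$$
We claim that
\begin{equation}\label{J}
J(a,b)=\pi|t||b-a|+O\big(K^{-1/4}(|a|+|b|)\big).
\end{equation}
Let $s=|a|+|b|$ and $X(v)=(b-a)/v$. The main term of \eqref{J} equals $\int_\R(1-\cos tX)\,dv$. The range $|v|\le2s/K$ contributes $O(s/K)$ to both integrals. Outside this range write $\Theta(v/b)-\Theta(v/a)=X+R$. By \eqref{Theta}, $\|R\|_2\ll(s/K)^{1/2}$. Also
$$|\cos t(X+R)-\cos tX|\le|tR|\min(1,|tX|)+t^2R^2,\qquad\|\min(1,|tX|)\|_2\ll(|t|s)^{1/2}.$$
So the error is $O\big(s(K^{-1}+|t|^{3/2}K^{-1/2}+t^2K^{-1})\big)$. This proves \eqref{J}, because $|t|\le K^{1/8}$.

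By \eqref{J} and Lemma \ref{LmW}, $\zeta_q\ll K\eps$ and $\E\sum\zeta_q\ll K$. Hence replacing $\prod(1-\zeta_q)$ by $\exp(-\sum\zeta_q)$ costs at most $\E\sum\zeta_q^2\ll K^2\eps$. Again by \eqref{J},
$$\E\Big|\sum_q\zeta_q-|t|\mathcal A\Big|\ll K^{-1/4},\qquad\text{where}\quad\mathcal A(x)=\pi\sum_q\varphi(q)\int_\T|F_q(y)-F_q(x)|\,dy .$$
The mean of $\mathcal A$ is $A_N=1+O(\eps^{1/2})$. Its variance is $O(\eps)$, by Lemma \ref{LmV} with $\gamma_q(a)=\int|F_q(y)-a|\,dy$. Thus $\E\big|\sum\zeta_q-|t|\big|\ll K^{-1/4}$, and the proposition follows. \hfill$\square$

\medskip
The proof of Theorem \ref{ThC} is now complete.

\subsection{Notes.}
Replacing the variables one group at a time is a form of Lindeberg's method. The independence of the resonances from their phases is also a step in \cite{K60} and \cite{DF20}. Only pairs of resonances are estimated above, so no higher order overlap bound for Duffin--Schaeffer sets is needed.

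\section{Coboundaries and the critical regularity.}\label{ScD}

\subsection{Convergent case. Proof of Theorem \ref{ThD}(a).}
This part holds for every $f\in L^2$. By \eqref{L1}, $\sum\varphi(q)\|F_q\|_1<\infty$. Let $f^{(n)}$ be the Fej\'er means of $f$. The corresponding functions $F_q^{(n)}$ are the Fej\'er means of $F_q$. By dominated convergence,
$$\sum_q\varphi(q)\|F_q^{(n)}-F_q\|_1\to0 .$$
Apply \eqref{weak} to the differences $f^{(n)}-f^{(n')}$. It shows that the functions $u^{(n)}$ of Lemma \ref{LmH} converge in measure on $\T^2$ to some $u$. The map $(\a,x)\mapsto(\a,x+\a)$ preserves measure, so $f(x)=u(\a,x+\a)-u(\a,x)$ almost everywhere. Thus $f$ is a coboundary for almost every $\a$, and
$$S_N=u(\a,x+N\a)-u(\a,x).$$
By Weyl's criterion, $(\a,x,x+N\a)$ converges in law to a uniform point $(\a,x,y)$ of $\T^3$. Approximate $u$ in measure by continuous functions. The resulting error in $S_N$ is small in probability uniformly in $N$, because $(\a,x+N\a)$ is uniform. Hence $S_N$ converges in law to $u(\a,y)-u(\a,x)$. \hfill$\square$

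\subsection{Divergent case. Proof of Theorem \ref{ThD}(b).}
The limit law follows from Theorem \ref{ThC}. Let $W$ be the measurable set of $\a$ for which $S_N(\a,\cdot)/A_N\to0$ in measure. It contains every $\a$ for which $f$ is a coboundary. For each $z>0$,
$$|W|\le\lim_{N\to\infty}\Prob(|S_N|\le zA_N)=\frac2\pi\arctan z .$$
Therefore $|W|=0$. \hfill$\square$

\subsection{Failure of the Cauchy law. Proof of Theorem \ref{ThS}.}
We now write $S_Ng$ for the ergodic sum of a function $g$. Let
$$g_N=\one_{[0,\frac1{4N})}-\one_{[\frac1{4N},\frac1{2N})},\qquad X_N=S_Ng_N .$$
The variable $X_N$ is integer valued and $\E X_N^2=\frac12$. Let $U$ be the number of $0\le n<N$ with $x+n\a\in[0,\frac1{2N})$. By pairwise independence, $\E U=\frac12$ and $\E U(U-1)\le\frac14$. Hence
\begin{equation}\label{nondeg}
\Prob(X_N=0)\ge\Prob(U=0)\ge\tfrac12,\qquad\Prob(|X_N|=1)\ge\Prob(U=1)\ge\tfrac14 .
\end{equation}
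We have $\|g_N\|_2^2=\frac1{2N}$ and $|\hat g_N(k)|\le1/|k|$. So $g_N$, and every partial sum of its Fourier series, satisfies $B_n\ll\min(1,\sqrt{n/N})$.

Put $N_0=1$. We choose $\lambda_j$, $N_j$ and trigonometric polynomials $p_j$ by induction. By Lemma \ref{LmH}, the ergodic sums of $\sum_{i<j}\lambda_ip_i$ form a tight family. Choose $\lambda_j\ge j$ so large that each of them exceeds $\lambda_j/j$ in absolute value with probability at most $1/j$. Since $b_n\to\infty$, we can then choose $N_j$ so large that
$$\lambda_j\sqrt{N_{j-1}/N_j}\le2^{-j},\qquad\lambda_j\min\big(1,\sqrt{n/N_j}\big)\le2^{-j}b_n\quad\text{for all }n .$$
Finally let $p_j$ be a partial sum of the Fourier series of $g_{N_j}$ with $\sqrt{N_j}\|p_j-g_{N_j}\|_2\le1/j$.

The series $f=\sum\lambda_jp_j$ converges in $L^2$, and $f$ satisfies $B_n\ll b_n$. By Lemma \ref{LmA}(a), the terms with $i>j$ contribute at most $2^{-j}$ to $S_{N_j}f$ in $L^2$, and $\|S_{N_j}p_j-X_{N_j}\|_2\le1/j$. Therefore $S_{N_j}f/\lambda_j-X_{N_j}\to0$ in probability. Along a subsequence, $X_{N_j}$ converges in law to an integer valued variable, which is nondegenerate by \eqref{nondeg}. \hfill$\square$

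\subsection{Notes.}
A measurable solution of the cohomological equation need not be integrable \cite{An}, so its existence cannot in general be read off from the formal Fourier series. For lacunary $f$, Herman \cite{He} showed that a measurable solution belongs to $L^2$. For $f\in\cB$ and almost every $\a$, Theorem \ref{ThD} says that a measurable solution exists if and only if $\sum_q\varphi(q)\|F_q\|_1<\infty$.

\end{document}
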